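\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\renewcommand{\thefthm}{\Alph{fthm}}
\newtheorem{fcor}[fthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fex}[fthm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
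\newcommand{\ka}{\kappa}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\gu}{\mathfrak{u}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\oi}[2]{\mathopen{]}#1,#2\mathclose{[}}

\title{BGG reciprocity at all weights\\ for symmetrizable Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Kato's higher level BGG reciprocity from positive integer levels in
certain affine types to all real weights of all symmetrizable Kac--Moody
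algebras. To each weight we attach two cyclic modules over the Borel subalgebra.
We show that the two families are $\Ext$-orthogonal, that they filter the
projective modules, and that they obey reciprocal branching rules under twisting
by any dominant weight. They include the thin and the thick Demazure modules.
These results hold in every characteristic, and for quantum groups at every
value of the parameter.

As a consequence, we answer Joseph's question on Demazure flags in all
symmetrizable types. For the complex current algebra of any affine type, we
obtain a BGG reciprocity at every real level.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\g$ be a symmetrizable Kac--Moody algebra with Borel subalgebra
$\gb=\h\oplus\gn$. An extremal weight vector of an integrable highest weight
module generates a finite-dimensional $\gb$-module, called a \emph{thin Demazure
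module}. In an integrable lowest weight module, the same construction gives a
\emph{thick Demazure module}. The quotient of a thick Demazure module by the
smaller ones is called a \emph{Demazure slice}. In finite type, van der
Kallen~\cite{vdK} proved that Demazure modules and slices are
$\Ext$-orthogonal; see also~\cite{Pol,Mat89}.

In affine type, the corresponding statement at level one is due to
Feigin--Kato--Makedonskyi, Cherednik--Kato and Chihara~\cite{FKM,CK,Chi}, with
the untwisted non-simply-laced types excluded. It is closely related to the BGG
reciprocity between global and local Weyl modules~\cite{BCM,BBCKL,CI}, whose
Iwahori and parahoric forms are studied in~\cite{FKMO,FKhM}. Kato~\cite{Kat}
treated every positive integer level $k$. He constructed modules $W^{(k)}_\la$
and $\bW^{(k)}_\la$ over the current algebra with
\begin{equation}\label{eqn:intro}
\ext^n\bigl(\bW^{(k)}_\la,(W^{(k)}_\mu)^\vee\bigr)\cong
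\begin{cases}\C& n=0 \text{ and } V_\la\cong V_\mu^*,\\ 0&\text{otherwise},\end{cases}
\end{equation}
where $V_\la$ is their common head, and he related the levels $k$ and $k+1$ by
filtrations. His theorem covers the types
\begin{equation}\label{eqn:types}
\mathsf A_\ell^{(1)},\ \mathsf D_\ell^{(1)},\ \mathsf E_{6,7,8}^{(1)},\
\mathsf A_{2\ell-1}^{(2)},\ \mathsf D_{\ell+1}^{(2)},\ \mathsf E_6^{(2)},\ \mathsf D_4^{(3)}.
\end{equation}
The proof is an induction on $k$, and it uses a property of these root systems
that fails for general affine algebras. The extension to the other affine types,
and to general Kac--Moody algebras, is raised in the introduction of~\cite{Kat}.

In this paper we remove the restrictions on the type, on the weight and on the
ground field. Let $P_\R$ be the real form of $\h^*$ and put $\bq(\la)=(\la,\la)$.
Let $\fB$ be the category of $\h$-semisimple $\gb$-modules with weights in
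$P_\R$, and let $\sQ_\la$ be the projective cover of the character $\C_\la$. For
\emph{every} $\la\in P_\R$ we define two quotients of $\sQ_\la$:
\begin{itemize}
\item $D_\la$ is the largest quotient whose weights $\mu$ satisfy $\bq(\mu)\le\bq(\la)$;
\item $\bD_\la$ is the largest quotient whose weights $\mu\ne\la$ satisfy $\bq(\mu)<\bq(\la)$.
\end{itemize}
The idea of ordering weights by $\bq$ is van der Kallen's, and Kato characterizes
his modules in this way in~\cite[\S5.3]{Kat}. Here we take it as the definition.

\begin{fthm}[$\doteq$ Theorems~\ref{thm:dual}, \ref{thm:crit}, \ref{thm:branch} and~\ref{thm:ident}]\label{f:main}
Let $\g$ be a symmetrizable Kac--Moody algebra, and let $\la,\mu,\nu\in P_\R$
with $\nu$ dominant.
\begin{enumerate}
\item If $\la$ is an extremal weight of an integrable highest weight module, then
$D_\la$ is a thin Demazure module, $D_{-\la}$ is a thick Demazure module, and
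$\bD_{-\la}$ is a Demazure slice.
\item We have
\[
\Ext^n_\fB(\bD_\la,D_\mu^\vee)\cong
\begin{cases}\C& n=0\text{ and }\la+\mu=0,\\0&\text{otherwise}.\end{cases}
\]
\item A bounded module $M$ is filtered by the modules $D_\ka$ if and only if
$\Ext^1_\fB(M,\bD_\ka^\vee)=0$ for all $\ka$. The same holds with $D$ and $\bD$ exchanged.
\item The module $D_\la\otimes\C_\nu$ is filtered by the $D_\ka$, the module
$\bD_\la\otimes\C_\nu$ is filtered by the $\bD_\ka$, and $\sQ_\la$ has
filtrations of both kinds.
\item The multiplicities satisfy
\[
(\sQ_\la:\bD_\mu)=[D_{-\mu}:\C_{-\la}],\qquad
(D_\la\otimes\C_\nu:D_\mu)=(\bD_{-\mu}\otimes\C_\nu:\bD_{-\la}).
\]
\end{enumerate}
All of this remains true for the hyperalgebra over any field, and for Lusztig's
divided power quantum group at any nonzero parameter in any field. The
characters of $D_\la$ and $\bD_\la$ do not depend on these choices.
\end{fthm}

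Filtrations of infinite-dimensional modules are indexed here by totally ordered
sets and are finite on each weight space. This is more general than the
convention of~\cite{Kat}; Remark~\ref{rem:index} shows that (3) requires it.

In 1985 Joseph~\cite[\S5.8]{Jos85} asked whether the twist of a Demazure module by
a dominant character has a Demazure flag. This was proved in finite type by Polo
and Mathieu~\cite{Pol,Mat89,Mat90}, and for symmetric Cartan matrices by
Joseph~\cite{Jos06} (see also~\cite{Nao}). Kato's theorem gives the twist by
$\La_0$ in the types~\eqref{eqn:types}. The analogue for crystals is
known~\cite{Jos03,LLM}. The general statement for modules is still listed as
expected in~\cite{GRV}, where its absence restricts the results on
Kostant--Kumar modules.

\begin{fcor}[$\doteq$ Corollary~\ref{cor:joseph}]
In every symmetrizable type and over every field, the twist of a thin Demazure
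module by a dominant integral weight is filtered by thin Demazure modules. The
restriction of a thin Demazure module to a standard Levi subalgebra is filtered
by thin Demazure modules of that subalgebra.
\end{fcor}

There is also a parabolic form of Theorem~\ref{f:main}. In affine type it gives
the following extension of~\cite[Theorem~1]{Kat}. Here $\la$ and $\mu$ are
dominant integral weights of the underlying simple Lie algebra, $P_\la$ is the
projective cover of $V_\la$, and we ignore the action of the centre.

\begin{fthm}[$\doteq$ Theorem~\ref{thm:par} and \S\ref{subsec:affine}]\label{f:affine}
Let $\g$ be a complex affine Lie algebra of any type. For each $k\in\R$ there
are graded quotients $W^{(k)}_\la$ and $\bW^{(k)}_\la$ of $P_\la$ with the
following properties.
\begin{enumerate}
\item The orthogonality~\eqref{eqn:intro} holds.
\item Let $k\le l$ be real numbers. Then $W^{(k)}_\mu$ is filtered by grading
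shifts of the $W^{(l)}_\la$, while $\bW^{(l)}_\la$ and $P_\la$ are filtered by
grading shifts of the $\bW^{(k)}_\mu$. The graded multiplicities satisfy
\[
(P_\la:\bW^{(k)}_\mu)_q=[W^{(k)}_\mu:V_\la]_q,\qquad
(\bW^{(l)}_\la:\bW^{(k)}_\mu)_q=(W^{(k)}_\mu:W^{(l)}_\la)_q .
\]
\item If $k\in\Z_{>0}$, then $W^{(k)}_\la$ is a thin Demazure module of level $k$,
and in the types~\eqref{eqn:types} both modules are those of~\cite{Kat}. The
modules $W^{(0)}_\la$ and $\bW^{(0)}_\la$ are the global and the local Weyl module.
\end{enumerate}
\end{fthm}

In particular, the reciprocity of Chari--Ion~\cite{CI} is the case $k=0$.
Non-integral levels give further modules.

\begin{fex}
In type $\mathsf A_1^{(1)}$, write $[n]$ for the character of $V_{n\varpi}$. The
graded character of $W^{(k)}_{4\varpi}$ is
\[
\begin{array}{ll}
{}[4]+(q+q^2+q^3)[2]+(q^2+q^4)[0] & (0<k\le 1),\\
{}[4]+(q+q^2)[2]+q^2[0] & (1<k\le 3/2),\\
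{}[4]+q[2]+q^2[0] & (3/2<k\le 2),\\
{}[4]+q[2] & (2<k\le 3),
\end{array}
\]
and it is $[4]$ for $k>3$. Thus the branching from level $1$ to level $2$ splits
into two steps, through a module that is not a Demazure module.
\end{fex}

Our definitions use the invariant form, and we do not treat non-symmetrizable
algebras. The parabolic statements are proved only over $\C$.

\medskip
\noindent\textit{An overview of the proof of Theorem~\ref{f:main}.}
\smallskip

The modules $D_\la$ and $\bD_\la$ are the zeroth homology of explicit complexes of
projective modules. The main task is to show that these complexes are
resolutions. The component of weight $\mu$ is a finite complex $C^S(\la,\mu)$,
where $S$ consists of the weights between $\la$ and $\mu$ that lie outside a level
set of $\bq$. We allow all real translates of the level sets at once, and argue
by induction on the height of $\beta=\mu-\la$. There are three ingredients.
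\begin{itemize}
\item \textit{Monotonicity.} Moving the level set changes $S$ one point at a time.
By induction, this shows that $H_{\ge2}=0$ and that $H_1$ can only grow with $S$.
So we may assume that $S$ is maximal.
\item \textit{Reflection.} If some simple reflection lowers $\beta$, then a
version of the Demazure functor for non-integral weights reduces the height.
\item \textit{The imaginary case.} Otherwise $C^S(\la,\mu)$ is quasi-isomorphic to
the full bar complex. Its $H_0$ is zero, and so is its Euler characteristic by
the denominator identity. Hence $H_1=0$.
\end{itemize}
Non-integral weights are needed in this induction even if one only wants the
result for integral ones. The branching rules are obtained in a similar way, by
moving continuously from $0$ to $\nu$. We use no result on Weyl modules or from
\cite{Kat} in the proof of Theorem~\ref{f:main}.

\medskip
\noindent\textit{Organization of the paper.}
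\smallskip

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:bar} introduces the
complexes. Section~\ref{sec:refl} proves the reflection theorem. The duality and
the filtration criterion are stated in Section~\ref{sec:statement}. They are
deduced in Section~\ref{sec:proof} from the vanishing theorem of
Section~\ref{sec:vanish}. Section~\ref{sec:branch} contains the branching rules,
Section~\ref{sec:dem} the comparison with Demazure modules, and
Section~\ref{sec:app} the applications to current algebras.

\section{Preliminaries}\label{sec:prelim}

Our general references are~\cite{Kac,Kum,Lus}.

\subsection{Weights}

Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with $I$
finite. Fix a finite-dimensional real vector space $P_\R$ with a nondegenerate
symmetric form, and linearly independent vectors $\al_i\in P_\R$ such that
$(\al_i,\al_j)=d_ia_{ij}$ with $d_i\in\Z_{>0}$. Let $\g$ be the Kac--Moody algebra
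with $\h^*=\C\otimes P_\R$, and let $W$ be its Weyl group. We do not require
$\dim\h$ to be minimal, so standard Levi subalgebras are included.

A \emph{weight} is any element of $P_\R$. Put $\pr i\la=(\al_i,\la)/d_i$. We call
$\la$ integral, dominant or strictly dominant if all $\pr i\la$ lie in $\Z$,
$\R_{\ge0}$ or $\R_{>0}$, respectively. Choose $\La_j$ with
$\pr i{\La_j}=\delta_{ij}$, and put $\rho=\sum_j\La_j$. The function
$\bq(\la)=(\la,\la)$ is $W$-invariant, and
\begin{equation}\label{eqn:norm}
\bq(\la+t\al_i)-\bq(\la)=2d_i\,t\,(\pr i\la+t).
\end{equation}
So on each line parallel to $\al_i$, it is a strictly increasing function of $|\pr i\cdot|$.

Let $Q=\sum\Z\al_i$ and $Q_+=\sum\Z_{\ge0}\al_i$, and let $\hgt$ be a linear form
with $\hgt\al_i=1$ for all $i$. We write $\la\le\mu$ if $\mu-\la\in Q_+$. The closed
and open intervals for this order are finite sets, denoted by $[\la,\mu]$ and $\oi\la\mu$.

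\subsection{The algebra $U$}

Fix a field $\kk$ and $\xi\in\kk^\times$. Let $U$ be the specialization at $v=\xi$
of Lusztig's $\Z[v^{\pm1}]$-form of the positive part of the quantum group. It is
$Q_+$-graded and is generated by the divided powers $E_i^{(n)}$. For $\xi=1$ it is
the hyperalgebra of $\gn$, and it is $U(\gn)$ if also $\kk=\C$. Let $U_i$ be the
span of the $E_i^{(n)}$, $n\ge0$. Let $\dot U$ be the corresponding specialization of
the modified quantum group, for the lattice spanned by the $\La_j$ and $\al_j$. Let
$\dot U_i$ be its subalgebra generated by all $E_i^{(n)}1_\la$ and $F_i^{(n)}1_\la$.

We use the following standard facts.
\begin{itemize}
\item[(U1)] There is an anti-involution $\sigma$ of $U$ fixing each $E_i^{(n)}$. We have
\[
(\ch U)^{-1}=\prod_{\gamma>0}(1-e^\gamma)^{\dim\g_\gamma}=\sum_{w\in W}(-1)^{\ell(w)}e^{\rho-w\rho}
\]
(\cite[\S14.4, 33.1.3]{Lus}, \cite[\S10.4]{Kac}).
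\item[(U2)] $U$ is a free right $U_i$-module with a homogeneous basis (\cite[14.3.2]{Lus}).
\item[(U3)] Multiplication identifies $U\otimes_{U_i}\dot U_i$ with a subalgebra
of $\dot U$. This follows from the triangular decomposition (\cite[\S23.2]{Lus}).
\item[(U4)] Let $\La$ be dominant integral. The integrable modules of highest
weight $\La$ and of lowest weight $-\La$ specialize to cyclic $\dot U$-modules
$L(\La)$ and ${}^\theta L(\La)$, with the same characters as over $\C$. We have
${}^\theta L(\La)\cong U/\sum_{i,\,n>\pr i\La}UE_i^{(n)}$
(\cite[14.3.2, 14.4.11]{Lus}). Every weight $\mu$ of $L(\La)$ satisfies
$\bq(\mu)\le\bq(\La)$, with equality exactly for $\mu\in W\La$
(\cite[Proposition~11.4]{Kac}). For $\mu\in W\La$ the weight space is spanned by one
vector $\bv_\mu$, and $E_i^{(m)}\bv_{s_i\mu}\in\kk^\times\bv_\mu$ if $m=\pr i\mu\ge0$.
\end{itemize}

\subsection{Categories of representations}

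Let $\fB$ be the category of $P_\R$-graded $U$-modules $M=\bigoplus_\la M_\la$, with
maps of degree zero. For $U=U(\gn)$ this is the category of the Introduction. Let
$\kk_\la$ be the one-dimensional module of weight $\la$. Its projective cover
$\sQ_\la$ is the free module on one generator of weight $\la$. The \emph{twist}
$M\otimes\kk_\nu$ is $M$ with all weights increased by $\nu$. We call $M$
\emph{bounded} if $\bigoplus_{\mu\le\la}M_\mu$ is finite-dimensional for every $\la$.

The dual $M^\vee$ has weight spaces $(M^\vee)_\la=(M_{-\la})^*$, and $U$ acts through
$\sigma$. For $U=U(\gn)$ it is isomorphic to the usual restricted dual. Put
\[
\cE^n(M,N):=\Ext^n_\fB(M,N^\vee).
\]
This is the dual of the weight zero part of $\Tor^U_n(N,M)$, where $N$ is a right
module through $\sigma$. Therefore
\begin{equation}\label{eqn:sym}
\cE^n(M,N)\cong\cE^n(N,M),\qquad \cE^n(M\otimes\kk_\nu,N)\cong\cE^n(M,N\otimes\kk_\nu).
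\end{equation}

A set $Z\subset P_\R$ is \emph{order-convex} if $[\la,\mu]\subset Z$ for all
$\la,\mu\in Z$. In this case $\tau_ZM=\bigoplus_{\la\in Z}M_\la$ is a subquotient of
$M$, and $\tau_Z$ is an exact functor. Let $\fB_Z$ be the category of modules with
weights in $Z$. We write $\tau_{\le\mu}$ when $Z=\mu-Q_+$.

\begin{lem}\label{lem:trunc}
\begin{enumerate}
\item If all weights of $N$ are $\ge\mu$, then $\cE^\bullet(M,N)\cong\cE^\bullet(\tau_{\le-\mu}M,N)$.
\item If $Z$ is order-convex, then $\Ext^\bullet_{\fB_Z}(M,N)\cong\Ext^\bullet_\fB(M,N)$ for $M,N\in\fB_Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Any module $K$ has a resolution by sums of modules $\sQ_\la$, where each $\la$ is
$\ge$ some weight of $K$. For $K=\ker(M\to\tau_{\le-\mu}M)$, these $\sQ_\la$ have no
nonzero map to $N^\vee$. This gives (1). For $K=M\in\fB_Z$, the module
$\tau_Z\sQ_\la$ is projective in $\fB_Z$ if $\la\in Z$ and is zero otherwise. It has the
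same maps to $N$ as $\sQ_\la$ has. This gives (2).
\end{proof}

\begin{defn}\label{def:filt}
A \emph{filtration} of a bounded module $M$ is a decreasing family of submodules
$M^t$, indexed by a totally ordered set, such that the \emph{factors}
$G^t=M^t/\sum_{s>t}M^s$ satisfy $\ch M=\sum_t\ch G^t$. Let $X=\{X_\la\}$ be a family
of modules. An \emph{$X$-filtration} is a filtration whose factors are finite
direct sums of members of $X$. The total number of summands $X_\la$ is denoted by $(M:X_\la)$.
\end{defn}

The module $\tau_{\le\mu}M$ is finite-dimensional. By counting dimensions, the
nonzero $\tau_{\le\mu}G^t$ are the successive quotients of a finite filtration of it.
Lemma~\ref{lem:trunc}(1) therefore gives the following.

\begin{lem}\label{lem:dev}
Suppose that all weights of $N$ are $\ge\mu$ for some $\mu$, and that
$\cE^{>0}(G^t,N)=0$ for all $t$. Then $\cE^{>0}(M,N)=0$ and
$\dim\cE^0(M,N)=\sum_t\dim\cE^0(G^t,N)$. \qed
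\end{lem}

\subsection{The modules $D_\la$ and $\bD_\la$}

For $\la\in P_\R$ we put
\[
D_\la:=\sQ_\la\Big/\sum_{\bq(\mu)>\bq(\la)}U\cdot(\sQ_\la)_\mu,\qquad
\bD_\la:=\sQ_\la\Big/\sum_{\mu\ne\la,\ \bq(\mu)\ge\bq(\la)}U\cdot(\sQ_\la)_\mu .
\]
Both modules are bounded. By~\eqref{eqn:norm}, we have $D_\la=\kk_\la$ if and only
if $\pr i\la>-1$ for all $i$.

\section{Partial bar complexes}\label{sec:bar}

For $S\subset P_\R$ and $\la\in P_\R$, define a complex $B^S(\la)$ of projective modules by
\[
B^S_n(\la)=\bigoplus_{\substack{\la=\ka_0<\ka_1<\dots<\ka_n\\ \ka_1,\dots,\ka_n\in S}}
\sQ_{\ka_n}\otimes U_{\ka_n-\ka_{n-1}}\otimes\dots\otimes U_{\ka_1-\ka_0}\qquad(n\ge0).
\]
All factors but the first are multiplicity spaces. The differential is
$\sum_{j=1}^n(-1)^j\mathsf d_j$, where $\mathsf d_j$ omits $\ka_j$ from the chain and multiplies
the two factors that involve $\ka_j$. The module $H_0(B^S(\la))$ is the quotient of
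$\sQ_\la$ by the submodule generated by the weights in $S\setminus\{\la\}$.

For $\la<\mu$, let $C^S(\la,\mu)$ be the component of weight $\mu$ of
$B^{S\setminus\{\mu\}}(\la)$. It is a finite complex of finite-dimensional spaces. It
depends only on $S\cap\oi\la\mu$, and it does not change if $S$, $\la$ and $\mu$ are
translated together. These complexes are a reduced form of the morphism complexes
in Drinfeld's dg quotient~\cite{Dri}.

\begin{lem}\label{lem:bar}
Let $\la<\mu$.
\begin{enumerate}
\item The complex $B^S(\la)_\mu$ equals $C^S(\la,\mu)$ if $\mu\notin S$, and it is acyclic if $\mu\in S$.
\item For $\ka\in\oi\la\mu\setminus S$ there is an exact sequence of complexes
\[
0\to C^S(\la,\mu)\to C^{S\cup\{\ka\}}(\la,\mu)\to\bigl(C^S(\ka,\mu)\otimes C^S(\la,\ka)\bigr)[1]\to0,
\]
where $[1]$ raises the homological degree by one.
\item For $\beta>0$, the Euler characteristic of $C^{\oi0\beta}(0,\beta)$ is the
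coefficient of $e^\beta$ in $1-(\ch U)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\mu\in S$, then the chains that avoid $\mu$ span a subcomplex. Omitting $\mu$
identifies the quotient with a shift of this subcomplex. So $B^S(\la)_\mu$ is the
cone of an isomorphism, which proves (1). In (2), the quotient is spanned by the
chains through $\ka$, and we cut each of them at $\ka$. In (3), the generating
function of the Euler characteristics is $\sum_{n\ge0}(-1)^n(\ch U-1)^{n+1}$.
\end{proof}

We write $B(\la)$ for $B^S(\la)$ with $S=\{\ka\mid\bq(\ka)>\bq(\la)\}$. Then $H_0(B(\la))=D_\la$.

\section{A reflection theorem}\label{sec:refl}

In this section we fix $i\in I$ and put $\al=\al_i$, $s=s_i$. A \emph{line} is a
coset of $\R\al$. For $\mu\in P_\R$, let $a\in[0,1)$ be the fractional part of $\pr i\mu$, and put
\[
\partial_ie^\mu=\frac{e^{s\mu}-e^{\mu+(1-a)\al}}{1-e^\al}.
\]
This is a finite sum. For $a=0$ it is the usual Demazure operator. The character of
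a complex means the alternating sum of the characters of its homology. By
Lemma~\ref{lem:bar}(1), $\ch B(\la)$ has finitely many terms on each line, so
$\partial_i$ can be applied to it.

\begin{thm}\label{thm:refl}
Let $\la\in P_\R$ with $\pr i\la\ge0$.
\begin{enumerate}
\item If $\mu\in\la+Q$, $\bq(\mu)=\bq(\la)$ and $\pr i\mu\ge0$, then
$H_\bullet(B(\la))_\mu\cong H_\bullet(B(s\la))_{s\mu}$.
\item If $\pr i\la\notin\Z$, $\bq(\mu)=\bq(\la)$ and $\pr i\mu>0$, then $H_\bullet(B(s\la))_\mu=0$.
\item We have $\ch B(s\la)=\partial_i\ch B(\la)$.
\end{enumerate}
\end{thm}

The proof adapts the derived Demazure functors of~\cite{Jos85,FKM} to non-integral weights.

\subsection{Strings}

A \emph{string} is a module $\tau_{[\ka,\ka+m\al]}\sQ_\ka$ with $m\in\Z_{\ge0}$. It has
the basis $E_i^{(n)}$, $0\le n\le m$. Its \emph{bottom} is $\ka$, its \emph{top} is
$\ka+m\al$, and its \emph{centre} is the real number $\pr i\ka+m$. The next lemma is
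a form of the vanishing of $H^\bullet(\mathbb P^1,\mathcal O(-1))$.

\begin{lem}\label{lem:string}
If $T'$ and $T$ are strings with centres $c-1$ and $c$, then $\Ext^\bullet_\fB(T',T)=0$.
\end{lem}

\begin{proof}
After a twist we may assume $c=0$. Consider the finite-dimensional graded
$U_i$-modules $V$, supported on one line, whose action extends to the modified
quantum group of $\mathfrak{sl}(2)$ so that $V_\ka$ has weight $\pr i\ka\in\Z$. Call a
direct sum of such modules \emph{integrable}. The strings with centre $0$ are the Weyl
modules. Call $M$ \emph{null} if $M\otimes\kk_{\al/2}$ is integrable. Thus $T'$ is null.

\emph{(a) If $M$ is null, then $\Ext^\bullet_{U_i}(M,T)=0$ in the graded category.}
The bounded derived category of finite-dimensional modules of quantum
$\mathfrak{sl}(2)$ is generated by the Weyl modules, and also by the dual Weyl modules.
So we may assume that $M$ is a string with weights $-m-1,\dots,m-1$, and replace $T$
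by a dual Weyl module $N$ with weights $-n,\dots,n$ in the same coset of $\Z\al$. Here
we record a weight by its value under $\pr i\cdot$, and $n\equiv m+1\pmod 2$. We use
Lemma~\ref{lem:trunc}(2) for $U_i$. If $n\le m-1$, then both modules have weights
between $-m-1$ and $m-1$. In that category $M$ is the projective cover of the weight
$-m-1$, which does not occur in $N$. If $n\ge m+1$, then both have weights between
$-n$ and $n$. In that category $N$ is the injective hull of the weight $n$, which does
not occur in $M$.

\emph{(b) If $M$ is null, then so is $\overline U\otimes_{U_i}M$, where
$\overline U=\bigoplus_{\beta\notin\Z\al}U_\beta$.}
It suffices to show that $\overline U\otimes_{U_i}V$ is integrable for $V$ as above.
After twisting by a weight orthogonal to $\al$, we may regard $V$ as a
$\dot U_i$-module. By (U3), $\dot U_i$ acts on
$U\otimes_{U_i}V=(U\otimes_{U_i}\dot U_i)\otimes_{\dot U_i}V$, and it preserves the
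component on each line. By (U1) and (U2), this module has the character
$\ch V\cdot\prod_{\gamma\ne\al}(1-e^\gamma)^{-\dim\g_\gamma}$. Each line contains only
finitely many roots, so these components are finite-dimensional. Now
$\overline U\otimes_{U_i}V$ is the sum of the components other than $V$.

Let $M\in\fB$ be null over $U_i$, and let $M'$ be the kernel of
$U\otimes_{U_i}M\to M$. This map splits over $U_i$, so $M'\cong\overline U\otimes_{U_i}M$
over $U_i$, and $M'$ is null by (b). By (U2) and (a), we have
$\Ext^\bullet_\fB(U\otimes_{U_i}M,T)=0$. Hence $\Hom_\fB(M,T)=0$ and
$\Ext^{n+1}_\fB(M,T)\cong\Ext^n_\fB(M',T)$. Induction on $n$, for all such $M$ at once,
proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:refl}}

Fix $N\ge0$. Let $Z$ be the union of the lines $\la+\beta+\R\al$, where
$\beta\in\sum_{j\ne i}\Z_{\ge0}\al_j$ and $\hgt\beta\le N$. It is order-convex. Since $N$ is
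arbitrary, it suffices to prove the assertions for weights in $Z$. We work in the
derived category $D^-(\fB_Z)$.

For $x\in\{\la,s\la\}$, consider the finite set
\[
\Pi_x=\{\ka\in(x+Q)\cap Z\mid\bq(\ka)\le\bq(\la)\}.
\]
We have $s\Pi_\la=\Pi_{s\la}$. Let $\cT_x$ be the triangulated subcategory generated by
the $\kk_\ka$ with $\ka\in\Pi_x$. Let $\cT_x^c$ be the one generated by the strings with
centre $c$ and weights in $\Pi_x$. By Lemma~\ref{lem:bar}(1), the complex
$B_x:=\tau_ZB(x)$ lies in $\cT_x$. Its terms are projective in $\fB_Z$, and those of
positive degree are generated in weights outside $\Pi_x$. Hence the natural map
\begin{equation}\label{eqn:corep}
\Hom(B_x,M)\longrightarrow\Hom(\tau_Z\sQ_x,M)=H_0(M)_x
\end{equation}
is bijective for $M=\kk_\ka[n]$ with $\ka\in\Pi_x$, and so for all $M\in\cT_x$.

We also note a consequence of~\eqref{eqn:norm}.
\begin{itemize}
\item[$(*)$] Suppose that a string with weights in $\Pi_x$ has a weight $\mu$ with
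$\bq(\mu)=\bq(\la)$. If $\pr i\mu\ge0$, then $\mu$ is its top and its centre is $\ge0$. If
$\pr i\mu\le0$, then $\mu$ is its bottom and its centre is $\le0$.
\end{itemize}

\emph{Step 1. Let $0\le c\le1$ with $c\equiv\pr ix\pmod\Z$. Then every $M\in\cT_x$ fits
into a distinguished triangle $M'\to M\to M''\to M'[1]$ with $M'\in\cT_x^{c-1}$ and $M''\in\cT_x^c$.}

By Lemmas~\ref{lem:string} and~\ref{lem:trunc}(2), there is no nonzero morphism from
$\cT^{c-1}_x$ to $\cT^c_x$. So the objects that admit such a triangle form a triangulated
subcategory, and we must show that it contains each $\kk_\ka$ with $\ka\in\Pi_x$. A nonempty
intersection of $\Pi_x$ with a line is the part of a coset of $\Z\al$ cut out by an
inequality $|\pr i\cdot|\le r$. It is thus the set of weights of a string whose centre lies
strictly between $-1$ and $1$. This centre is $c-1$ or $c$. Removing the top from such a set
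lowers the centre by $1$, and removing the bottom raises it by $1$. We can therefore remove the
points one at a time so that the centre is always $c-1$ or $c$. Taking the corresponding
strings in order of increasing length, we obtain every $\kk_\ka$.

\emph{Step 2.} Let $a$ be the fractional part of $\pr i\la$. Apply Step~1 to $x=s\la$,
$c=1-a>0$ and $M=B_{s\la}$. By $(*)$ and~\eqref{eqn:corep}, we have $\Hom(B_{s\la},M'')=0$.
Since also $\Hom(M'[1],M'')=0$, we get $M''=0$. Hence $B_{s\la}\in\cT_{s\la}^{-a}$. If
$a>0$, then assertion (2) follows from $(*)$.

\emph{Step 3.} The reflection $s$ moves the set of weights of a string with centre $c$ by
$-c\al$. So twisting by $a\al$ is an equivalence from $\cT^{-a}_{s\la}$ to $\cT^a_\la$. Thus
$B':=B_{s\la}\otimes\kk_{a\al}$ lies in $\cT^a_\la$, and it corepresents the functor
$M\mapsto H_0(M)_{s\la+a\al}$ on $\cT^a_\la$.

Let $\mu$ be as in (1). Then $m=\pr i\mu-a$ lies in $\Z_{\ge0}$, and $\mu-m\al=s\mu+a\al$. A
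string with centre $a$ contains $\mu$ if and only if it contains $\mu-m\al$. If it does, and its
weights lie in $\Pi_\la$, then these are its top and bottom by $(*)$. Therefore
\begin{equation}\label{eqn:Em}
E_i^{(m)}\colon H_\bullet(M)_{s\mu+a\al}\longrightarrow H_\bullet(M)_\mu
\end{equation}
is bijective for the generators of $\cT^a_\la$, and hence for all $M\in\cT^a_\la$. Taking
$\mu=\la$, we see that $B'$ corepresents $M\mapsto H_0(M)_\la$ on $\cT^a_\la$.

Now apply Step~1 to $x=\la$, $c=a$ and $M=B_\la$. By~\eqref{eqn:corep}, the object $M''$
corepresents the same functor on $\cT^a_\la$. So $M''\cong B'$, and we have a triangle
\[
M'\to B_\la\to B'\to M'[1],\qquad M'\in\cT_\la^{a-1}.
\]
For $\mu$ as in (1), we have $H_\bullet(M')_\mu=0$ by $(*)$. Together with~\eqref{eqn:Em}, this gives
\[
H_\bullet(B_\la)_\mu\cong H_\bullet(B')_\mu\cong H_\bullet(B')_{s\mu+a\al}=H_\bullet(B_{s\la})_{s\mu},
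\]
which is (1). Finally, $\partial_i$ kills the character of a string with centre $a-1$, and
multiplies that of a string with centre $a$ by $e^{-a\al}$. Applying $\partial_i$ to
$\ch B_\la=\ch M'+\ch B'$ gives (3). \qed

\section{Statement of the main theorems}\label{sec:statement}

The algebra $\g$, the field $\kk$ and the parameter $\xi$ remain arbitrary.

\begin{thm}[Duality]\label{thm:dual}
For all $\la,\mu\in P_\R$ we have
\[
\Ext^n_\fB(\bD_\la,D_\mu^\vee)\cong
\begin{cases}\kk&n=0\text{ and }\la+\mu=0,\\0&\text{otherwise}.\end{cases}
\]
Moreover $\Ext^{>0}_\fB(D_\la,D_\mu^\vee)=0$, and the characters of $D_\la$ and $\bD_\la$ are
independent of $(\kk,\xi)$.
\end{thm}

From now on, $X$ denotes one of the families $D$ and $\bD$, and $X'$ denotes the other.

\begin{thm}[Filtration criterion]\label{thm:crit}
For a bounded module $M$, the following are equivalent:
\begin{enumerate}
\item $M$ has an $X$-filtration;
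\item $\cE^n(M,X'_\mu)=0$ for all $n>0$ and $\mu\in P_\R$;
\item $\cE^1(M,X'_\mu)=0$ for all $\mu\in P_\R$.
\end{enumerate}
In this case $(M:X_\la)=\dim\cE^0(M,X'_{-\la})$.
\end{thm}

\section{A vanishing theorem}\label{sec:vanish}

A \emph{quadric} is a function $f$ on $P_\R$ such that $f-\bq$ is affine. Equivalently,
$f=\bq(\cdot+\chi)-c$ with $\chi\in P_\R$ and $c\in\R$. Translates and convex combinations
of quadrics are quadrics. Let $\la<\mu$. We call $S\subset\oi\la\mu$ \emph{admissible} if
there is a quadric $f$ with
\[
f(\la)\le0,\qquad f(\mu)\le0,\qquad S=\{\ka\in\oi\la\mu\mid f(\ka)>0\}.
\]
The empty set is admissible. Put
\[
K=\{\beta\in Q_+\setminus\{0\}\mid\pr i\beta\le0\text{ for all }i\in I\}.
\]

\begin{thm}\label{thm:vanish}
Let $\la<\mu$ and $\beta=\mu-\la$.
\begin{enumerate}
\item If $S$ is admissible, then $H_n(C^S(\la,\mu))=0$ for all $n>0$.
\item If $\beta\in K$, then $C^{\oi\la\mu}(\la,\mu)$ is acyclic.
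\end{enumerate}
\end{thm}

We prepare two lemmas. The identity in the second one is due to Kac~\cite{Kac80}.

\begin{lem}\label{lem:step}
If $S\subsetneq S'$ are admissible, then $S\cup\{\ka\}$ is admissible for some $\ka\in S'\setminus S$.
\end{lem}

\begin{proof}
Let $f$ and $f'$ define $S$ and $S'$. After subtracting a small constant, we may assume that
$f<0$ on $[\la,\mu]\setminus S$ and $f'<0$ on $[\la,\mu]\setminus S'$. For $0\le t\le1$, the
quadric $f_t=(1-t)f+tf'$ is positive on $S$ and negative on $[\la,\mu]\setminus S'$. Take the
least $t$ for which $f_t$ has a zero in $S'\setminus S$, and let $Y$ be the set of these zeros.
Let $\ka$ be a vertex of the convex hull of $Y$. Some affine function is positive at $\ka$ and
negative on $Y\setminus\{\ka\}$. Adding a small positive multiple of it to $f_t$, we get a quadric
that defines $S\cup\{\ka\}$.
\end{proof}

\begin{lem}\label{lem:kac}
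Let $\beta\in K$ and $0<\eta<\beta$. Then $(\eta,\beta-\eta)\le0$, and equality implies $\eta\in K$.
\end{lem}

\begin{proof}
Write $\beta=\sum m_i\al_i$ and $\eta=\sum x_im_i\al_i$, where $i$ runs over the support of
$\beta$ and $0\le x_i\le1$. Then
\[
(\eta,\beta-\eta)=\sum_ix_i(1-x_i)m_i(\al_i,\beta)+\frac12\sum_{i\ne j}m_im_j(\al_i,\al_j)(x_i-x_j)^2,
\]
and every term is $\le0$. If the sum is zero, then $x_i=x_j$ whenever $(\al_i,\al_j)\ne0$. In
that case $(\al_i,\eta)=x_i(\al_i,\beta)\le0$ for $i$ in the support. For the other $i$ the
inequality $(\al_i,\eta)\le0$ is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
We prove both assertions, for all pairs $\la<\mu$, by induction on $\hgt\beta$. Write
$C^S=C^S(\la,\mu)$.

\emph{Monotonicity.} Let $S$ be admissible with quadric $f$, and let $\ka\in\oi\la\mu\setminus S$.
Then $f(\ka)\le0$, so the induction hypothesis applies to $C^S(\la,\ka)$ and $C^S(\ka,\mu)$. The
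last term in Lemma~\ref{lem:bar}(2) thus has homology only in degree $1$. Hence
$H_n(C^S)\to H_n(C^{S\cup\{\ka\}})$ is injective for $n=1$ and bijective for $n\ge2$. By
Lemma~\ref{lem:step}, the same holds for every inclusion of admissible sets. The complex
$C^\emptyset$ is concentrated in degree $0$, so
\begin{equation}\label{eqn:H2}
H_{n}(C^S)=0\qquad\text{for all admissible $S$ and all $n\ge2$}.
\end{equation}
For (1), it remains to show that $H_1(C^S)=0$ when $S$ is a \emph{maximal} admissible set. Fix
such an $S$, with quadric $f$.

\emph{Case 1: $\pr i\beta>0$ for some $i$.} If $\beta\in\Z\al_i$, then $S=\emptyset$ because $f$ is
convex along $\al_i$, and we are done. Assume $\beta\notin\Z\al_i$.

Add to $f$ the affine function of $\hgt$ that takes the values $-f(\la)$ at $\la$ and $-f(\mu)$ at
$\mu$. It is nonnegative on $[\la,\mu]$, so no point leaves $S$, and none enters by maximality. We
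may therefore assume $f(\la)=f(\mu)=0$. Next choose $\zeta\in P_\R$ with $(\beta,\zeta)=0$ and
$(\al_i,\zeta)\ne0$. For small $\varepsilon$, adding $2\varepsilon(\cdot-\la,\zeta)$ to $f$ preserves these two
equalities, and it preserves $S$ by maximality. If $f=\bq(\cdot+\chi)-c$, this replaces $\chi$ by
$\chi+\varepsilon\zeta$. So we may assume $\pr i{\la+\chi}\notin\Z$. After translating by $\chi$, we have
\[
\bq(\la)=\bq(\mu),\qquad C^S=B(\la)_\mu,\qquad \pr i\la<\pr i\mu,
\]
and the last two numbers are not integers.

If $\pr i\la<0<\pr i\mu$, then $C^S$ is acyclic by Theorem~\ref{thm:refl}(2) applied to $s_i\la$.
Otherwise the two numbers have the same sign. Then Theorem~\ref{thm:refl}(1), applied to
$(\la,\mu)$ or to $(s_i\la,s_i\mu)$, gives
\[
H_\bullet(C^S)\cong H_\bullet(B(s_i\la))_{s_i\mu}.
\]
If $s_i\beta\notin Q_+$, then the right-hand side is zero. Otherwise $0<\hgt s_i\beta<\hgt\beta$, and
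it vanishes in positive degrees by induction.

\emph{Case 2: $\beta\in K$.} We may assume $\la=0$. The quadric $g(\eta)=(\eta,\eta-\beta)$ vanishes
at $0$ and $\beta$, and it is nonnegative on $[0,\beta]$ by Lemma~\ref{lem:kac}. For $t<1$ close to
$1$, the quadric $(1-t)f+tg$ is positive on $S$ and at every point of $\oi0\beta$ where $g>0$. By
maximality, $S$ contains all these points. So $\oi0\beta\setminus S\subset K$ by Lemma~\ref{lem:kac}.

Add the points of $\oi0\beta\setminus S$ to $S$ one at a time, in order of increasing height. When
$\ka$ is added, all of $\oi0\ka$ is already present. The complex $C^{\oi0\ka}(0,\ka)$ is acyclic by
the induction hypothesis (2). By Lemma~\ref{lem:bar}(2), no step changes the homology. Thus $C^S$
is quasi-isomorphic to $C:=C^{\oi0\beta}$, and $H_n(C)=0$ for $n\ge2$ by~\eqref{eqn:H2}.

The weight $\beta$ is not a multiple of a simple root, and the $E_i^{(n)}$ generate $U$. Hence
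\[
H_0(C)=U_\beta\Big/\sum_{0<\eta<\beta}U_{\beta-\eta}U_\eta=0 .
\]
We have $(\beta,\beta)\le0$, whereas $\beta=\rho-w\rho$ would give $(\beta,\beta)=2(\rho,\beta)>0$. So the
Euler characteristic of $C$ is zero, by Lemma~\ref{lem:bar}(3) and (U1). It follows that
$H_1(C)=0$. This proves (1) and (2) for $\beta$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

Fix a total order $\lhd$ that makes $P_\R$ an ordered vector space with $0\lhd\al_i$ for all $i$; a
suitable lexicographic order will do. Define a total order $\prec$, depending on $X$, as follows.
We put $\mu\prec\la$ if $\bq(\mu)<\bq(\la)$. When $\bq(\mu)=\bq(\la)$, we put
\[
\mu\prec\la\iff\la\lhd\mu\quad(X=D),\qquad\qquad\mu\prec\la\iff\mu\lhd\la\quad(X=\bD).
\]
Then $X_\la$ is the largest quotient of $\sQ_\la$ with all weights $\preceq\la$. Negation exchanges the
orders attached to $X$ and $X'$. So the module
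\[
\nabla_\la:=(X'_{-\la})^\vee
\]
has all weights $\preceq\la$, and it contains $\kk_\la$.

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Let $S=\{\ka\mid\ka\succ\la\}$. We claim that $B^S(\la)$ is a projective resolution of $X_\la$. By
Lemma~\ref{lem:bar}(1) and Theorem~\ref{thm:vanish}, it suffices to show that $S\cap\oi\la\mu$ is
admissible when $\mu>\la$ and $\mu\notin S$. For $X=D$, use the quadric $\bq-\bq(\la)$. For $X=\bD$,
use $\bq-\bq(\la)+\varepsilon\hgt(\cdot-\la)$ with small $\varepsilon>0$. This proves the claim. In
particular, $\ch X_\la$ is determined by $\ch U$, so it is independent of $(\kk,\xi)$.

If all weights of $N$ are $\preceq\la$, then the resolution shows that $\Ext^\bullet_\fB(X_\la,N)$ is $N_\la$
in degree zero and vanishes in other degrees. Take $N=\nabla_{-\mu}$ with $-\mu\preceq\la$. We find that
$\cE^n(X_\la,X'_\mu)$ is $\kk$ if $n=0$ and $\la+\mu=0$, and is zero otherwise. If instead $\la\prec-\mu$,
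then $-\la$ precedes $\mu$ in the order attached to $X'$. By~\eqref{eqn:sym}, we may then exchange the
roles of the two modules. This proves the first assertion.

For the second, we may assume $\bq(\mu)\le\bq(\la)$ by~\eqref{eqn:sym}. Then the terms of positive degree
in $B(\la)$ have no nonzero map to $D_\mu^\vee$.
\end{proof}

Let $M$ be bounded. Let $F_\la M$ and $F'_\la M$ be the submodules generated by the weights
$\succeq\la$ and $\succ\la$, respectively, and put $\gr_\la M=F_\la M/F'_\la M$. Only finitely many
weights of $M$ lie below a given weight for the order $\le$. Hence $(F_\la M)_\la$ is a filtration in the sense of
Definition~\ref{def:filt}. There are natural surjections
\begin{equation}\label{eqn:can}
X_\la\otimes(\gr_\la M)_\la\longrightarrow\gr_\la M .
\end{equation}
The next proof is the usual argument for highest weight categories~\cite{CPS,Rin}, carried out
below one weight at a time.

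\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Theorem~\ref{thm:dual} and Lemma~\ref{lem:dev} show that (1) implies (2) and the multiplicity
formula. Clearly (2) implies (3). Assume (3). We show that all maps~\eqref{eqn:can} are bijective,
which gives (1).

Let $R_\la$ be the kernel of~\eqref{eqn:can}, and suppose that some $R_\la$ has a weight $\gamma$. Only
finitely many $\la$ satisfy $\tau_{\le\gamma}R_\la\ne0$. Take the least one for $\prec$. Let $\mu\le\gamma$ be a
weight of $R_\la$ that is minimal for $\le$. Then $\mu\prec\la$, and $R_\la$ maps onto
$\kk_\mu\subset\nabla_\mu$. Since $\Hom(X_\la,\nabla_\mu)=0$, we get $\Ext^1(\gr_\la M,\nabla_\mu)\ne0$. The
module $F'_\la M$ is generated by weights that do not occur in $\nabla_\mu$. So
$\Hom(F'_\la M,\nabla_\mu)=0$, and hence $\Ext^1(F_\la M,\nabla_\mu)\ne0$.

By the choice of $\la$, the module $\tau_{\le\mu}(M/F_\la M)$ has a finite filtration by modules
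$\tau_{\le\mu}X_\ka$. Lemma~\ref{lem:trunc}(1) and Theorem~\ref{thm:dual} give
$\Ext^2(M/F_\la M,\nabla_\mu)=0$. So $\Ext^1(M,\nabla_\mu)$ maps onto $\Ext^1(F_\la M,\nabla_\mu)\ne0$.
This contradicts (3).
\end{proof}

\section{Branching rules}\label{sec:branch}

\begin{thm}\label{thm:branch}
Let $\la,\mu,\nu\in P_\R$.
\begin{enumerate}
\item The module $\sQ_\la$ has an $X$-filtration, and $(\sQ_\la:X_\mu)=\dim(X'_{-\mu})_{-\la}$.
\item The module $D_\la$ has a $\bD$-filtration.
\item If $\nu$ is strictly dominant, then $\bD_\la\otimes\kk_\nu$ has a $D$-filtration.
\item If $\nu$ is dominant, then $X_\la\otimes\kk_\nu$ has an $X$-filtration, and
\[
(D_\la\otimes\kk_\nu:D_\mu)=(\bD_{-\mu}\otimes\kk_\nu:\bD_{-\la}).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Assertions (1) and (2) follow from Theorems~\ref{thm:dual} and~\ref{thm:crit}.

We prove (3). For $t\in\R$ put $X_\mu\{t\}=X_{\mu-t\nu}\otimes\kk_{t\nu}$, and for $\mu<\ka$ put
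\[
t(\mu,\ka)=\frac{\bq(\ka)-\bq(\mu)}{2(\ka-\mu,\nu)} .
\]
The denominator is positive. So $D_\mu\{t\}$ is the quotient of $\sQ_\mu$ by the submodule generated by
the weights $\ka>\mu$ with $t<t(\mu,\ka)$. For $\bD_\mu\{t\}$ the condition is $t\le t(\mu,\ka)$.

Fix $\mu_0\in P_\R$ and consider the statements
\begin{align*}
\mathsf a(t)&:\quad\cE^{>0}(\bD_\la,\bD_\mu\{t\})=0\quad\text{for all }\mu\ge\mu_0,\\
\mathsf b(t)&:\quad\cE^{>0}(\bD_\la,D_\mu\{t\})=0\quad\text{for all }\mu\ge\mu_0 .
\end{align*}
Theorem~\ref{thm:dual} gives $\mathsf b(0)$. By (2), the module $D_\mu\{t\}$ is filtered by modules
$\bD_\ka\{t\}$ with $\ka\ge\mu$. So $\mathsf a(t)$ implies $\mathsf b(t)$, by~\eqref{eqn:sym} and
Lemma~\ref{lem:dev}. Let $\Theta$ be the finite set of numbers $t(\mu,\ka)$ with
$\mu_0\le\mu<\ka\le-\la$. Suppose that $t<t'$ and that no element of $\Theta$ lies strictly between
them. Then
\begin{equation}\label{eqn:wall}
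\tau_{\le-\la}D_\mu\{t\}=\tau_{\le-\la}\bD_\mu\{t'\}\qquad(\mu\ge\mu_0).
\end{equation}
So $\mathsf b(t)$ implies $\mathsf a(t')$, by Lemma~\ref{lem:trunc}(1). After finitely many steps we
obtain $\mathsf a(1)$. In particular $\cE^{>0}(\bD_\la\otimes\kk_\nu,\bD_{\mu_0-\nu})=0$. Since $\mu_0$ is
arbitrary, (3) follows from Theorem~\ref{thm:crit}.

We prove (4). Fix $\la$ and $\mu$. As in~\eqref{eqn:wall}, the modules $D_\la$ and
$\bD_{\la-\varepsilon\rho}\otimes\kk_{\varepsilon\rho}$ have the same image under $\tau_{\le-\mu-\nu}$ for small
$\varepsilon>0$. The weight $\nu+\varepsilon\rho$ is strictly dominant. Hence, by (3),
\[
\cE^{n}(D_\la\otimes\kk_\nu,\bD_\mu)\cong\cE^{n}(\bD_{\la-\varepsilon\rho}\otimes\kk_{\nu+\varepsilon\rho},\bD_\mu)=0\qquad(n>0).
\]
By~\eqref{eqn:sym}, we have $\cE^n(D_\la\otimes\kk_\nu,\bD_\mu)\cong\cE^n(\bD_\mu\otimes\kk_\nu,D_\la)$ for all
$n\ge0$. Theorem~\ref{thm:crit} now gives both filtrations, and the case $n=0$ gives the equality of
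multiplicities.
\end{proof}

\begin{rem}
Dominance of $\nu$ is necessary in (4). Suppose $\pr i\nu<0$, and choose $\la$ with
$\pr j\la>-1$ for all $j$ and $\pr i{\la+\nu}\le-1$. Then $D_\la\otimes\kk_\nu=\kk_{\la+\nu}$ has no
$D$-filtration. Nor can $\kk_\nu$ be replaced by an arbitrary thin Demazure module: by
Hodges~\cite{Hod}, the tensor product need not even have a $\bD$-filtration.
\end{rem}

For $J\subset I$, let $U_J$ be the subalgebra generated by the $U_j$ with $j\in J$. Everything above
applies to $U_J$, with the same space $P_\R$. We denote the resulting modules by $D^J_\la$ and $\bD^J_\la$.

\begin{cor}\label{cor:levi}
For all $\la\in P_\R$ and $J\subset I$, the restriction of $D_\la$ to $U_J$ has a $D^J$-filtration.
\end{cor}

\begin{proof}
Fix $\mu$, and put $\nu=N\sum_{i\notin J}\La_i$ with $N$ large. Let $\ka<\ka'$ lie in the finite set
$[\la,-\mu]$. Then $\bq(\ka'+\nu)-\bq(\ka+\nu)$ equals $\bq(\ka')-\bq(\ka)$ if
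$\ka'-\ka\in\sum_{j\in J}\Z\al_j$, and it is positive otherwise. So
$\tau_{\le-\mu}(D_{\ka+\nu}\otimes\kk_{-\nu})=\tau_{\le-\mu}D^J_\ka$ over $U_J$ for all $\ka\ge\la$. By
Theorem~\ref{thm:branch}(4), the module $\tau_{\le-\mu}D_\la$ has a finite filtration by such modules.
Lemma~\ref{lem:trunc}(1) and Theorem~\ref{thm:dual} for $U_J$ give
$\Ext^1_{U_J}(D_\la,(\bD^J_\mu)^\vee)=0$. Now apply Theorem~\ref{thm:crit} for $U_J$.
\end{proof}

\section{Comparison with Demazure modules}\label{sec:dem}

\begin{prop}\label{prop:inj}
Let $\la\in P_\R$ and $m=\pr i\la\ge0$. Then $\ch D_{s_i\la}=\partial_i\ch D_\la$. If $m\in\Z$, then the
map $D_\la\to D_{s_i\la}$ induced by right multiplication by $E_i^{(m)}$ is injective.
\end{prop}

\begin{proof}
Since $B(\la)$ resolves $D_\la$, the first assertion is Theorem~\ref{thm:refl}(3).

For the second we may assume $m>0$. Let $M$ be $D_\la$ or $D_{s_i\la}$, and consider the filtration
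$F_\bullet M$ for $X=\bD$. We have $\gr_\mu M=0$ unless $\bq(\mu)=\bq(\la)$, and in that case
$(\gr_\mu M)_\mu=M_\mu$. The maps~\eqref{eqn:can} are bijective by Theorem~\ref{thm:branch}(2) and the
proof of Theorem~\ref{thm:crit}. It therefore suffices to prove injectivity on the weight spaces $\mu$
with $\bq(\mu)=\bq(\la)$. For such $\mu$,
\[
(D_\la)_\mu=U_{\mu-\la}\Big/\sum_{\bq(\ka)>\bq(\la)}U_{\mu-\ka}U_{\ka-\la},
\]
and $\sigma$ identifies this space with $(D_{-\mu})_{-\la}$. Our map becomes
\begin{equation}\label{eqn:transp}
E_i^{(m)}\colon(D_{-\mu})_{-\la}\longrightarrow(D_{-\mu})_{-s_i\la}.
\end{equation}
We may assume $\mu\in\la+Q$. By Corollary~\ref{cor:levi}, the module $D_{-\mu}$ is filtered over $U_i$ by
modules $D^{\{i\}}_\ka$ with $\pr i\ka\in\Z$ and $\bq(\ka)\le\bq(\la)$. Such a module is $\kk_\ka$ if
$\pr i\ka\ge0$, and it is the string from $\ka$ to $s_i\ka$ otherwise. By~\eqref{eqn:norm}, it has the weight
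$-\la$ only if $\ka=-\la$, and then $E_i^{(m)}$ maps its bottom onto its top. So~\eqref{eqn:transp} is injective.
\end{proof}

\begin{thm}\label{thm:ident}
Let $\La$ be dominant integral and $\la\in W\La$. Then $D_\la$ is isomorphic to the thin Demazure module
$U\bv_\la\subset L(\La)$, and $D_{-\la}$ is isomorphic to the thick Demazure module
$U\cdot{}^\theta L(\La)_{-\la}\subset{}^\theta L(\La)$. The modules $\bD_{\pm\la}$ are their quotients by the
submodules generated by their other extremal weight vectors.
\end{thm}

\begin{proof}
By (U4) and~\eqref{eqn:norm}, we have $D_{-\La}={}^\theta L(\La)$. We can pass from $-\la$ to $-\La$ by
finitely many steps $\ka\mapsto s_i\ka$ with $\pr i\ka>0$. Proposition~\ref{prop:inj} thus embeds $D_{-\la}$
into ${}^\theta L(\La)$, which settles the thick case.

We have $D_\La=\kk_\La$. So Proposition~\ref{prop:inj} shows that $\ch D_\ka$, for $\ka\in W\La$, is given by
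the Demazure character formula. It is therefore the character of a thin Demazure module over $\C$
\cite[Theorem~8.2.9]{Kum}. In particular
\begin{equation}\label{eqn:bound}
\ch D_\ka\le\ch L(\La)\qquad\text{coefficientwise}.
\end{equation}
Choose a sequence $i_0,i_1,\dots$ in which each element of $I$ occurs infinitely often. Put $\la_0=\la$. Put
$\la_{n+1}=s_{i_n}\la_n$ if $\pr{i_n}{\la_n}>0$, and $\la_{n+1}=\la_n$ otherwise. Proposition~\ref{prop:inj} gives
inclusions $D_{\la_n}\subset D_{\la_{n+1}}$. By (U4), there are compatible surjections
$D_{\la_n}\to U\bv_{\la_n}$, and hence a map $\bigcup_nD_{\la_n}\to L(\La)$. The operators $F_{i_n}^{(r)}$ with $r>0$
kill $\bv_{\la_{n+1}}$, so they preserve $U\bv_{\la_{n+1}}$ by (U3). The image of our map is thus stable under all
$F_i^{(r)}$. It contains $\bv_\La$ by (U4), so it is $L(\La)$. By~\eqref{eqn:bound} the map is bijective, and so
$D_\la\cong U\bv_\la$.

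The last assertion follows from the definition of $\bD_{\pm\la}$ and (U4).
\end{proof}

Over $\C$, inclusions between thick Demazure modules are governed by the Bruhat order~\cite{Kas}. So
$\bD_{-\la}$ is the Demazure slice of~\cite{CK,Kat}. This completes the proof of Theorem~\ref{f:main}.

\begin{cor}\label{cor:joseph}
Let $M\subset L(\La)$ be a thin Demazure module. For each dominant integral $\nu$, the module
$M\otimes\kk_\nu$ has a finite filtration by thin Demazure modules. For each $J\subset I$, the module $M$ has a
finite filtration by thin Demazure modules of $U_J$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:branch}(4) and Corollary~\ref{cor:levi} to $M\cong D_\la$. If $D_\mu$ occurs in
$M\otimes\kk_\nu$, then $\mu$ is a weight of $L(\La)\otimes L(\nu)$. So it is $W$-conjugate to a dominant integral
weight, and Theorem~\ref{thm:ident} applies. In the same way, each weight of $M$ is conjugate under the Weyl
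group of $J$ to a weight that is dominant integral for $J$.
\end{proof}

\section{Applications to current algebras}\label{sec:app}

In this section $\kk=\C$ and $U=U(\gn)$.

\subsection{Parabolic subalgebras}

Let $J\subset I$ be of finite type, with Weyl group $W_J$ and parabolic subalgebra $\gp=\gl\oplus\gu\supset\gb$.
Let $\fC$ be the category of $\gp$-modules that belong to $\fB$ and are sums of finite-dimensional
$\gl$-modules. Its simple objects are the simple $\gl$-modules $V_\la$ with highest weight in
\[
P^+_J=\{\la\in P_\R\mid\pr j\la\in\Z_{\ge0}\text{ for all }j\in J\}.
\]
Let $\la_-$ be the lowest weight of $V_\la$, and put $\la^*=-\la_-$. The projective cover of $V_\la$ is
\[
P_\la=U(\gp)\otimes_{U(\gl)}V_\la=U(\gb)\otimes_{U(\gb\cap\gl)}V_\la .
\]
Let $N\in\fC$. By Kostant's theorem on the cohomology of $\gn\cap\gl$, we have $\Ext^{>0}_\fB(P_\la,N)=0$ and
$\Hom_\fB(P_\la,N)=\Hom_\fC(P_\la,N)$. Hence $\Ext^\bullet_\fC=\Ext^\bullet_\fB$ on $\fC$, as in~\cite[\S2.1]{Kat}.

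Let $W_\la$ be the largest quotient of $P_\la$ in $\fC$ whose weights $\mu$ satisfy $\bq(\mu)\le\bq(\la)$. Let
$\bW_\la$ be the largest quotient $M$ of $P_\la$ such that the weights $\mu$ of $\gu M$ satisfy $\bq(\mu)<\bq(\la)$.
For $W$- and $\bW$-filtrations we require all terms to be $\gp$-submodules.

\begin{lem}\label{lem:par}
Let $\la\in P_J^+$.
\begin{enumerate}
\item We have $W_\la\cong D_{\la_-}$ in $\fB$. The module $\bW_\la$ has a $\bD$-filtration whose factors are the
$\bD_\mu$ with $\mu\in W_J\la$, each occurring once.
\item Let $M\in\fC$ be bounded. If $M$ has a $D$-filtration, then it has a $W$-filtration. If it has a
$\bD$-filtration, then it has a $\bW$-filtration.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\deg\mu=(\mu,\sum_{i\notin J}\La_i)$, and choose $\lhd$ so that $\deg\mu<\deg\ka$ implies $\mu\lhd\ka$. Each set
$Y=\{\mu\mid\bq(\mu)=c,\ \deg\mu=d\}$ is then an interval for $\prec$.

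On the weights of $V_\ka$, the function $\deg$ is constant, and $\bq$ attains its maximum exactly on $W_J\ka$. If
$V_\ka\subset M$, then its lowest weight vector generates the $\gp$-submodule $U(\gp)V_\ka$ over $\gb$. So the
weights of $M$ above $Y$ generate over $\gb$ a $\gp$-submodule. The same is true of the weights in or above $Y$,
and of the weights with $\bq>c$. Now $P_\la$ is the quotient of $\sQ_{\la_-}$ by the relations $E_j^{(n)}$ with
$j\in J$ and $n>-\pr j{\la_-}$. Their weights have $\bq>\bq(\la)$. Hence $W_\la\cong D_{\la_-}$.

Let $G$ be the submodule generated by the weights in or above $Y$, modulo the one generated by the weights
above $Y$. As $Y$ varies, these are the factors of a filtration of $M$ by $\gp$-submodules. Let $m_\ka$ be the
multiplicity of $V_\ka$ in $G$, for $\ka\in Y\cap P^+_J$. These constituents generate $G$, and $G$ has no weight
above $Y$. So there is a surjection
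\begin{equation}\label{eqn:layer}
\bigoplus_\ka W_\ka^{\oplus m_\ka}\to G\quad(X=D),\qquad\qquad\bigoplus_\ka\bW_\ka^{\oplus m_\ka}\to G\quad(X=\bD).
\end{equation}
Suppose that $M$ has an $X$-filtration. Then $G$ is filtered by the modules
$\gr_\mu M\cong X_\mu\otimes(\gr_\mu M)_\mu$ with $\mu\in Y$.

Let $X=\bD$. No weight in $Y$ is both $\succ\mu$ and $\le\mu$, so $(\gr_\mu M)_\mu=G_\mu$. This space has dimension
$m_\ka$ if $\mu\in W_J\ka$, and it is zero for the other $\mu\in Y$. If $M=W_\la$ and $\la\in Y$, then $G=\bW_\la$. In view of
Theorem~\ref{thm:branch}(2), this completes the proof of (1). For general $M$, it now shows that the two sides
of~\eqref{eqn:layer} have the same character.

Let $X=D$. The weight $\ka_-$ is the greatest element of $W_J\ka$ for $\prec$, and it does not occur in
$V_{\ka'}$ for any other $\ka'\in Y\cap P_J^+$. So $(\gr_{\ka_-}M)_{\ka_-}=G_{\ka_-}$, which has dimension $m_\ka$. Hence
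$\ch G\ge\sum_\ka m_\ka\ch W_\ka$.

In both cases~\eqref{eqn:layer} is bijective, which proves (2).
\end{proof}

\begin{thm}\label{thm:par}
Let $\la,\mu\in P^+_J$, and let $\nu$ be dominant with $\pr j\nu=0$ for all $j\in J$.
\begin{enumerate}
\item The space $\Ext^n_\fC(\bW_\la,W_\mu^\vee)$ is $\C$ if $n=0$ and $\la=\mu^*$, and it is zero otherwise.
\item The modules $P_\la$ and $W_\la\otimes\C_\nu$ have $W$-filtrations. The modules $P_\la$ and
$\bW_\la\otimes\C_\nu$ have $\bW$-filtrations.
\item We have $(P_\la:\bW_\mu)=[W_{\mu^*}:V_{\la^*}]$ and
$(W_\la\otimes\C_\nu:W_\mu)=(\bW_{\mu^*}\otimes\C_\nu:\bW_{\la^*})$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (1) follows from Lemma~\ref{lem:par}(1) and Theorem~\ref{thm:dual}. By Lemma~\ref{lem:par}(1) and
Theorems~\ref{thm:crit} and~\ref{thm:branch}, the modules in (2) have $D$- or $\bD$-filtrations, respectively.
So (2) follows from Lemma~\ref{lem:par}(2). By (1) and Lemma~\ref{lem:dev}, the multiplicities are
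$(M:\bW_\mu)=\dim\cE^0(M,W_{\mu^*})$ and $(M:W_\mu)=\dim\cE^0(M,\bW_{\mu^*})$. Together with~\eqref{eqn:sym},
this gives (3).
\end{proof}

\subsection{Affine type: proof of Theorem~\ref{f:affine}}\label{subsec:affine}

Let $\g$ be affine, with the vertex $0$, the weights $\La_0$ and $\delta$, and the invariant form as
in~\cite[Chapter~6]{Kac}. Take $J=I\setminus\{0\}$. Then $\gp$ is the current algebra, extended by the centre and
the degree operator. For $\la$ in the span of the finite roots we have
\[
\bq(\la+k\La_0+m\delta)=(\la,\la)+2km .
\]
For such $\la\in P_J^+$ and for $k\in\R$, define
\[
W^{(k)}_\la:=W_{\la+k\La_0},\qquad\bW^{(k)}_\la:=\bW_{\la-k\La_0}.
\]
Twisting by $\La_0$ changes only the action of the centre. Twisting by $m\delta$ is the grading shift $q^m$, and
$\ext$ denotes the sum of the groups $\Ext_\fC$ over all shifts. Since $\delta$ is orthogonal to $Q$, we have
$W_{\ka+m\delta}=q^mW_\ka$ and $\bW_{\ka+m\delta}=q^m\bW_\ka$.

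Parts (1) and (2) of Theorem~\ref{f:affine} are now Theorem~\ref{thm:par} with $\nu=(l-k)\La_0$. To remove the
stars from the multiplicities, use the automorphism of the Dynkin diagram that fixes $0$ and induces
$\la\mapsto\la^*$ on finite weights.

Let $k\in\Z_{>0}$. Every integral weight of level $k$ is $W$-conjugate to a dominant one. By
Lemma~\ref{lem:par}(1) and Theorem~\ref{thm:ident}, the module $W^{(k)}_\la$ is the thin Demazure module of weight
$\la_-+k\La_0$. Likewise $\bW^{(k)}_\la$ is the thick Demazure module of weight $\la_--k\La_0$, divided by the submodule
generated by its extremal vectors of positive degree. These are the definitions of~\cite[\S2.2]{Kat}.

Let $k=0$. The global Weyl module is the quotient of $P_\la$ in which the highest weight vector of $V_\la$ is killed
by the root spaces with positive finite part. These relations have weights with $\bq>\bq(\la)$. Conversely, the
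finite weights of the global Weyl module lie in the convex hull of $W_J\la$, where $\bq\le\bq(\la)$ with equality
only on $W_J\la$. So $W^{(0)}_\la$ is the global Weyl module. We obtain $\bW^{(0)}_\la$ from it by killing the vectors
of finite weight $\la$ in positive degree, so $\bW^{(0)}_\la$ is the local Weyl module. \qed

\begin{rem}\label{rem:index}
In~\cite[\S5.2]{Kat}, filtrations are indexed by $\Z_{\ge0}$, with one module at each step. This agrees with
Definition~\ref{def:filt} for finite-dimensional modules, and the multiplicities never depend on the convention.
We do not claim filtrations of that form for infinite-dimensional modules, and an $\Ext^1$-criterion cannot
produce them in general.

For an example, take type $\mathsf A_1^{(1)}$, where the $\bW^{(1)}_\la$ are twists of the global Weyl modules. Let
$M=\bigwedge^2(V_\varpi[t])\subset V_\varpi^{\otimes2}[t_1,t_2]$. The submodule $(t_1-t_2)\,\mathrm{Sym}^2(V_\varpi[t])$ is a
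shift of the global Weyl module of weight $2\varpi$. The quotient is an infinite sum of shifts of the trivial
module, which is the global Weyl module of weight $0$. So $M$ satisfies the $\Ext$-vanishing. In a filtration
indexed by $\Z_{\ge0}$, the terms after the unique factor of weight $2\varpi$ would be nonzero trivial submodules.
But $M$ has no nonzero invariant vector.
\end{rem}

\end{document}
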